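\documentclass[11pt]{amsart}
\usepackage[hmargin=0.9in,height=8.6in]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\ox}{\overline{\xi}}

\begin{document}
\title[Coexistence in the neutral multitype contact process]{Coexistence in the neutral multitype contact process on the plane and the genealogy of its front}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Neuhauser's multitype contact process on $\Z^2$ when all types have the same birth and death rates. For every supercritical birth rate and every finite initial configuration, we prove that with positive probability all the types that are initially present survive forever. Moreover, almost surely on survival, the number of individuals alive at time $s$ whose progeny never dies out tends to infinity with $s$. No assumption is made on the limit shape. The proof combines a shape theorem with a polynomial error and an inequality which prevents two almost flat pieces of the limit shape from meeting at an angle. Together they show that ancestral lines cannot travel around the front.
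\end{abstract}

{\small {\it AMS 2020 subject classifications}: 60K35, 82C22, 92D15, 92D25}

\section{Introduction}

Genetic drift and spatial expansion have opposite effects on neutral diversity. In a two-dimensional habitat drift removes diversity from every bounded region, whereas expansion may carry families away from each other before they can be lost. In this paper we show that, for the contact process in the plane, expansion is strong enough to keep any finite number of neutral types alive forever.

In the \emph{neutral multitype contact process} each site of $\Z^d$ is either vacant (state $0$) or occupied by an individual of type $i\in\{1,\dots,k\}$. If $n_i(x)$ is the number of nearest neighbours of $x$ of type $i$, the transitions at $x$ are
\begin{equation}\label{rates}
i\to0\quad\text{at rate }1,\qquad\qquad 0\to i\quad\text{at rate }\lambda\, n_i(x).
\end{equation}
The set of occupied sites is Harris' contact process, and we assume that $\lambda$ is larger than its critical value $\lambda_c$. The question is whether, starting from finitely many individuals among which every type is represented,
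\begin{equation}\label{coex}
\p(\text{all the $k$ types are present at all times})>0.
\end{equation}
Our main result, Theorem \ref{main}, is that \eqref{coex} holds on $\Z^2$ for every $k$ and every $\lambda>\lambda_c$. To our knowledge this was not known for $k=2$ in any dimension $d\geq2$, for any value of $\lambda$.

We review the closest earlier work. The model was introduced by Neuhauser \cite{N}. She showed that with equal rates the process clusters when $d\le2$, and has equilibria containing both types when $d\geq3$. These results describe bounded windows and do not decide \eqref{coex}. On $\Z$, Andjel, Miller and Pardoux \cite{AMP} and Valesin \cite{V} determined the initial configurations from which a given type can survive. Cox and Schinazi \cite{CS} studied the process on trees, and Mountford, Barrios Pantoja and Valesin \cite{MBV} treated unequal birth rates on $\Z^d$.

If the deaths are removed from \eqref{rates}, one obtains the multitype Richardson model. Coexistence of two types in that model was proved by H\"aggstr\"om and Pemantle \cite{HP} in the plane, and by Garet and Marchand \cite{GM05} and Hoffman \cite{H05} in every dimension. Hoffman \cite{H08} later related the number of coexisting types to the number of sides of the limit shape. These proofs use the fact that the type of a site is found by comparing first-passage times, which is no longer true when individuals die.

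Kordzakhia and Lalley \cite{KL} met the same obstacle in a growth model in which occupied sites can change type. They proved coexistence under the hypothesis that the limit shape is uniformly curved, using curvature to control the direction of ancestral lines, much as Newman \cite{Ne} did for geodesics. We follow this general plan, with an inequality that we can prove in place of the hypothesis. The preprint \cite{O} establishes strict convexity and differentiability of the planar Richardson shape. It concerns the model without deaths, and we make no use of it.

The results and the organization of the paper are as follows.
\begin{itemize}
\item[(1)] In Section \ref{sec_shape} we state a shape theorem for the contact process with an error of order $t^{6/7}$.
\item[(2)] Section \ref{sec_flat} contains the central step. For unit vectors $x,y,z$ of the norm associated with the limit shape, we show that if $\|x+y\|$ and $\|y+z\|$ are at least $2-\varepsilon$, then $\|x+z\|\geq2-\varepsilon^{\kappa}$.
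\item[(3)] In Section \ref{sec_gen} we prove that the ancestral line of an individual at the front stays at the front. The inequality in (2) then keeps apart the ancestral lines that come from different parts of the front, and this gives \eqref{coex}.
\item[(4)] Section \ref{sec_rem} discusses the meaning of the result and the case $d\geq3$, which we do not settle.
\end{itemize}

\section{Notation and prerequisites}

From now on $d=2$ and $\lambda>\lambda_c$ is fixed. The letters $c,C$ denote positive constants that depend only on $\lambda$ and may change from line to line. We write $|x|$ for the Euclidean norm and $[x]$ for a lattice point closest to $x$. Events indexed by $n$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(n^{-q})$ for every $q$, uniformly in any other parameters. This property is preserved under intersections of polynomially many events.

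\subsection{The contact process}
We use the graphical construction on $\Z^2\times\R$. Each site carries death marks at rate $1$, and each ordered pair of neighbours carries arrows at rate $\lambda$. A \emph{path} is a right-continuous step function from a time interval to $\Z^2$ that jumps only along arrows and meets no death mark. We write $(x,s)\to(y,t)$ if a path joins these two points, and $(x,s)\to\infty$ if an infinite path starts at $(x,s)$. Set
\[
\xi^A_t=\{y:(x,0)\to(y,t)\text{ for some }x\in A\},\qquad
\ox_t=\{y:\Z^2\times\{s\}\to(y,t)\text{ for all }s<t\}.
\]
Thus $\ox$ is the stationary process with the upper invariant law. The law of the construction is invariant under translations and under $x\mapsto-x$. It is also invariant under $(x,t)\mapsto(-x,-t)$ combined with the reversal of all arrows. We refer to this last symmetry as \emph{duality}.

We will use the following facts. The first three are consequences of the work of Bezuidenhout and Grimmett \cite{BG}; see \cite[Theorem I.2.30]{L} for (K1), and \cite{DG,D,GM14} for (K2) and (K3).
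\begin{itemize}
\item[(K1)] $\p(\xi^{\{0\}}_t\neq\emptyset,\ \xi^{\{0\}}\text{ dies out})\le Ce^{-ct}$, and $\p(\xi^A\text{ dies out})\le e^{-c\,\#A}$.
\item[(K2)] There is $c_0>0$ such that $\p(\xi^{\{0\}}_t\ne\emptyset,\ x\in\xi^{\Z^2}_t\setminus\xi^{\{0\}}_t)\le Ce^{-ct}$ whenever $|x|\le c_0t$.
\item[(K3)] There is a norm $\|\cdot\|$ on $\R^2$, with closed unit ball $\B$, with the following property. Almost surely on survival, for every $\varepsilon>0$ and all large $t$, the set $\xi^{\{0\}}_t$ is contained in $(1+\varepsilon)t\B$ and agrees with $\xi^{\Z^2}_t$ on $(1-\varepsilon)t\B$.
\item[(K4)] The probability that a chain of $j$ consecutive arrows, with increasing times in $[0,t]$, starts at a given site is at most $(4\lambda t)^j/j!$. This is at most $e^{-j}$ if $j\geq C_1t$, where $C_1=4e^2\lambda$. The same holds for chains that end at a given site.
\end{itemize}
The last fact is a first moment bound. We denote by $\mathcal R$ the set of linear forms $\rho$ on $\R^2$ with $\max_{\B}\rho=1$, so that $\|x\|=\max_{\rho\in\mathcal R}\rho(x)$.

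\subsection{Ancestral paths}
Let $\xi$ be a contact process built on the graphical construction, possibly $\ox$. A path $\gamma$ on $[s,t]$ is \emph{ancestral for $\xi$} if $\gamma(s)\in\xi_s$ and each jump of $\gamma$ lands on a site that is vacant in $\xi$ just before the jump. Following births backwards shows that each $x\in\xi_t$ is the endpoint of exactly one ancestral path on $[s,t]$. The individual at $(x,t)$ is called a \emph{descendant} of the one at $(\gamma(s),s)$. The process \eqref{rates} is obtained by keeping types constant along ancestral paths. Directly from the definition:
\begin{itemize}
\item[(M)] If $\xi'\subset\xi$ are two such processes, $\gamma$ is ancestral for $\xi$ on $[s,t]$ and $\gamma(s)\in\xi'_s$, then $\gamma$ is ancestral for $\xi'$.
\end{itemize}

\section{The shape theorem with a polynomial error}\label{sec_shape}

In this section we state the quantitative form of (K3) on which the rest of the paper relies. Throughout,
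\[
\alpha=6/7.
\]
We call $(x,s)$ an \emph{$r$-source} if a path of duration $r$ starts there, and an \emph{$r$-sink} if a path of duration $r$ ends there. The proof of the next result is given in Appendix \ref{App_A}.

\begin{proposition}\label{shape}
Let $n^{1/200}\le r\le n$. The following holds w.o.p.\ as $n\to\infty$, simultaneously for all $(x,s),(y,t)\in\Z^2\times\R$ such that $|x|,|s|\le n^{16}$ and $u:=t-s\in[0,n^{16}]$.
\begin{itemize}
\item[(a)] If $(x,s)\to(y,t)$, then $\|y-x\|\le u+u^\alpha+r$.
\item[(b)] If $(x,s)$ is an $r$-source, $(y,t)$ is an $r$-sink and $\|y-x\|\le u-u^\alpha-2r$, then $(x,s)\to(y,t)$.
\end{itemize}
\end{proposition}

\section{Flat pieces of the limit shape}\label{sec_flat}

For $x,y\in\partial\B$ define
\[
g(x,y)=2-\|x+y\|.
\]
This quantity vanishes exactly when $x$ and $y$ lie on a common supporting line of $\B$. The aim of this section is the following result.

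\begin{theorem}\label{three}
There are $\kappa,\varepsilon_0\in(0,1)$ such that, for all $x,y,z\in\partial\B$ and $\varepsilon\in(0,\varepsilon_0]$,
\[
g(x,y)\le\varepsilon\ \text{ and }\ g(y,z)\le\varepsilon\quad\Longrightarrow\quad g(x,z)\le\varepsilon^\kappa.
\]
\end{theorem}

The idea is as follows. Suppose that two flat pieces meet at an angle at $v$. Moving along a flat piece costs almost nothing, so the process can inspect many disjoint space-time tubes of velocity $v$ and use the best one. A path in such a tube is therefore unlikely to get ahead of the limit shape. This forces the paths of velocity $v$ to fit in very thin tubes. In a very thin tube, however, a small change of the rates does allow a path to get ahead.

\subsection{Tubes in the direction of a corner}
We take $\kappa=10^{-7}$ and argue by contradiction. Suppose that, for an arbitrarily small $\varepsilon$, there are $b_1,v,b_2\in\partial\B$ with $g(b_1,v)\le\varepsilon$, $g(v,b_2)\le\varepsilon$ and $g(b_1,b_2)>\varepsilon^\kappa$. Put
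\[
n=\varepsilon^{-1/2},\qquad\theta=n^{-10^{-6}}.
\]
This assumption is in force until the end of the section. All statements are understood for $n$ larger than a constant that depends only on $\lambda$.

Choose $\rho_i\in\mathcal R$ with $\rho_i(b_i+v)=\|b_i+v\|$. Since $\rho_i(b_1+b_2)<2-\varepsilon^\kappa$ and $\varepsilon^\kappa\geq\theta+\varepsilon$, we have
\begin{equation}\label{corner}
\rho_i(v)\geq1-n^{-2},\qquad\rho_i(b_i)\geq1-n^{-2},\qquad\rho_{3-i}(b_i)\le1-\theta,\qquad i=1,2.
\end{equation}
In particular $\rho_{3-i}(v-b_i)\geq\theta/2$ and $\rho_1(b_1)\rho_2(v)-\rho_1(v)\rho_2(b_1)\geq\theta/2$. The second inequality bounds $|\det(\rho_1,\rho_2)|$ from below by $c\theta$. Hence
\begin{equation}\label{coord}
|b_i-v|\geq c\theta,\qquad\text{and}\qquad|x|\le C\theta^{-1}\big(|\rho_1(x)|+|\rho_2(x)|\big),\quad x\in\R^2.
\end{equation}

The \emph{$i$-deficit} from $(x,s)$ to $(y,t)$, or of a path joining these points, is
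\[
(t-s)-\rho_i(y-x).
\]
Deficits add up under concatenation. By Proposition \ref{shape}(a), w.o.p.\ paths of duration $u$ have deficits at least $-u^\alpha-r$. For $z\in\R^2$ and $w>0$ consider the tube
\[
\mathcal T(z,w)=\{(x,t):|x-z-tv|\le w\}.
\]
The existence of a path that stays in a tube depends only on the marks and arrows in that tube. Let $\beta=1/60$.

\begin{lemma}\label{nogain}
Let $n^{1/100}\le w\le n$, $z\in\R^2$, $t_0\in\R$ and $i\in\{1,2\}$. The probability that $\mathcal T(z,w)$ contains a path that starts at time $t_0$, has duration at most $n$, and has $i$-deficit less than $-w^{1-\beta}$, is at most $w^{-\beta}$. The same bound holds for paths that end at time $t_0$.
\end{lemma}

\begin{proof}
Duality preserves deficits and maps tubes to tubes, so it suffices to prove the first statement. We may take $t_0=0$. Suppose that the probability exceeds $w^{-\beta}$, and set $a=w^{1-\beta}$ and $r=w^{1-2\beta}$.

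(i) Cover the possible starting sites by $Cw^{4\beta}$ discs of radius $r$ centred at lattice points, and translate the most likely disc to the origin. We find that the following event $G$ has probability at least $cw^{-5\beta}$: the tube $\mathcal T(0,3w)$ contains a path of duration at most $n$ and $i$-deficit less than $-a$, which starts at time $0$ within distance $r$ of the origin.

Let $J=\lceil w^{6\beta}\rceil$, $m=\lceil C_2w/\theta\rceil$ and $h=\lceil C_2r\rceil$, where $C_2$ is a large constant. Note that $Jm\le w^{1+7\beta}$. Given $(x,s)\in\Z^2\times\Z$, consider the translates of $G$ by
\[
(x+[jmb_i],\,s_j),\qquad s_j=s+h+jm,\qquad j=1,\dots,J.
\]
By \eqref{coord} the corresponding tubes are disjoint, so these $J$ events are independent. The probability that none of them occurs is at most $\exp(-cw^\beta)$. Hence, w.o.p., at least one of them occurs for every $(x,s)$ with $|x|,|s|\le n^{16}$. We fix a realization for which this is true, for which (a) and (b) of Proposition \ref{shape} hold, and for which $(0,0)$ is an $r$-source. Such realizations have positive probability.

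(ii) Let $(x,s)\in\Z^2\times\Z$ be an $r$-source with $|x|,|s|\le n^{16}/2$. We claim that there is an $r$-source $(x',s')\in\Z^2\times\Z$ such that
\begin{equation}\label{step}
(x,s)\to(x',s'),\qquad s'-s\le n^2,\qquad (s'-s)-\rho_i(x'-x)\le-a/2.
\end{equation}
Take $j$ for which the translate of $G$ occurs, and let $\gamma$ be a path on $[s_j,s_j+t]$ that realizes it. By (a) we have $a\le t^\alpha+r$, so $t\geq3r$. The point $(y,s_j+r)$, where $y=\gamma(s_j+r)$, is an $r$-sink. Again by (a), $\|y-x\|\le jm+Cr$, with $C$ independent of $C_2$. The time elapsed since $s$ is $u=h+jm+r\le2w^{1+7\beta}$, and $u^\alpha\le r$ because $\alpha(1+7\beta)<1-2\beta$. If $C_2$ is large, (b) therefore gives $(x,s)\to(y,s_j+r)$.

Now let $s'=\lfloor s_j+t-r\rfloor\geq s_j+r$ and $x'=\gamma(s')$. Then $(x',s')$ is an $r$-source, and the first two assertions in \eqref{step} hold. By \eqref{corner}, the $i$-deficit from $(x,s)$ to $(\gamma(s_j),s_j)$ is at most $h+jmn^{-2}+Cr\le Cr$. The $i$-deficit of $\gamma$ is less than $-a$, and by (a) the part of $\gamma$ after time $s'$ has $i$-deficit at least $-3r$. So the deficit in \eqref{step} is at most $Cr-a\le-a/2$.

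(iii) Starting from $(0,0)$, apply \eqref{step} a number $R=\lceil n^{13}\rceil$ of times. By (a), all the points obtained satisfy $|x|,|s|\le Cn^{15}$, so the iteration is legitimate. It produces a path of duration at most $Rn^2$ and $i$-deficit at most $-Ra/2$. Then (a) yields $Ra/2\le(Rn^2)^\alpha+r$. This is false, since $15\alpha<13$.
\end{proof}

Define the crossing probability
\[
q(L,w)=\sup_{z\in\R^2}\p\big(\mathcal T(z,w)\text{ contains a path on }[0,L]\big),
\]
which is non-increasing in $L$. The next lemma shows that a tube can be narrowed at the price of shortening it by a slightly larger factor.

\begin{lemma}\label{narrow}
Let $n^{1/100}\le w\le n$ and $0<L\le n$. Put $w'=w^{1-\beta/2}$ and $L'=L(w'/w)^{15/14}$. If $q(L,w)>1/2$, then $q(L',w')>1/2$.
\end{lemma}

\begin{proof}
Suppose that $q(L',w')\le1/2$ and fix $z\in\R^2$. Let $a=w^{1-\beta}$, $k=\lfloor(w/w')^{15/14}\rfloor$ and $t_j=jL/k$ for $0\le j\le k$. Note that $k=o(w^\beta)$. We apply Lemma \ref{nogain} at each $t_j$, for both values of $i$ and both directions of time. Outside an event of probability $4(k+1)w^{-\beta}=o(1)$, every path $\gamma$ on $[0,L]$ in $\mathcal T(z,w)$ satisfies
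\begin{equation}\label{mono}
D_i(t_j)-a\le D_i(t)\le D_i(t_{j+1})+a,\qquad t\in[t_j,t_{j+1}],\quad 0\le j<k,\quad i=1,2,
\end{equation}
where $D_i(t)=t-\rho_i(\gamma(t))$.

(i) Consider a path in the tube that satisfies \eqref{mono}, and set $y(t)=\gamma(t)-z-tv$. By \eqref{corner}, the increments of $D_i$ and of $-\rho_i(y)$ over any subinterval of $[0,L]$ differ by at most $1$. Define
\[
\Delta_j=\sum_{i=1}^2\big(D_i(t_{j+1})-D_i(t_j)+2a\big).
\]
By \eqref{mono} each summand is at least $a$, and $|D_i(t)-D_i(t_j)|\le\Delta_j$ on $[t_j,t_{j+1}]$. The sum over $j$ telescopes and $|y|\le w$, so $\sum_j\Delta_j\le Cw+4ka\le Cw$. From \eqref{coord} we obtain
\begin{equation}\label{osc}
\sum_{j<k}\omega_j\le Cw/\theta,\qquad\text{where }\ \omega_j=\sup_{t\in[t_j,t_{j+1}]}|y(t)-y(t_j)|.
\end{equation}

(ii) Let $I=\{j<k:\omega_j>w'/4\}$. Put $z_0=[y(0)]$. For $1\le j<k$ put $z_j=z_{j-1}$ if $|y(t_j)-z_{j-1}|\le w'/2$, and $z_j=[y(t_j)]$ otherwise. By \eqref{osc}, both $\#I$ and the number of changes in the sequence $(z_j)$ are at most $N:=\lceil Cw/(\theta w')\rceil$. For $j\notin I$, the path stays in $\mathcal T(z+z_j,w')$ during $[t_j,t_{j+1}]$.

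There are at most $(k+1)^{2N}(Cw^2)^{N+1}\le e^{CN\log n}$ possibilities for $I$ and $(z_j)$. The time intervals are disjoint and have length at least $L'$. For each possibility, the required crossings therefore exist with probability at most $2^{-(k-N)}$. Finally $N\log n=o(k)$, because $(w/w')^{1/14}\geq n^{1/168000}$ is much larger than $\theta^{-1}\log n$. Thus $\mathcal T(z,w)$ is crossed with probability $o(1)$, uniformly in $z$, and so $q(L,w)\le1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
\textit{Step 1.} We show that $q(n,n^{7/8})>1/2$. By (K1) there is a fixed finite set $Q$ such that $\xi^Q$ survives with probability at least $9/10$. By duality, with probability at least $4/5$ there are $x\in Q$ with $(x,0)\to\infty$ and $y\in[(n-2n^\alpha)v]+Q$ with $y\in\ox_n$. We use Proposition \ref{shape} with $r=\sqrt n$. By (b), w.o.p.\ any two such points are joined by a path $\gamma$.

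By \eqref{corner} both deficits of $\gamma$ are at most $3n^\alpha$, and by (a) every part of $\gamma$ has deficits at least $-2n^\alpha$. So the deficits of $\gamma$ on $[0,t]$ are at most $5n^\alpha$ in absolute value, for all $t\le n$. By \eqref{coord}, $|\gamma(t)-tv|\le Cn^\alpha/\theta\le n^{7/8}$, as required.

\textit{Step 2.} Start from $(L,w)=(n,n^{7/8})$ and apply Lemma \ref{narrow} repeatedly, until $w\le n^{1/80}$ for the first time. We have $w\geq n^{1/100}$ throughout, and $Lw^{-15/14}$ keeps its initial value $n^{1/16}$. At the end $L\geq n^{1/16}\geq w^5$. Hence
\begin{equation}\label{thin}
q(w^5,w)>1/2\qquad\text{for some }w\in[n^{1/100},n^{1/80}].
\end{equation}

\textit{Step 3.} We now change the rates inside the tube. Changes of measure of this kind are a standard way to bound fluctuations from below; see for instance \cite{C}. Let $L=w^5$ and $\eta=w^{-7/2}$. By \eqref{thin} there is $z$ such that the event $H$ that $\mathcal T(z,w)$ contains a path on $[0,L]$ has probability larger than $1/2$.

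Let $\p'$ be the law of the graphical construction with all the rates divided by $1+\eta$. Under $\p'$, the mean number $\mu$ of marks and arrows on which $H$ depends is at most $CLw^2=C\eta^{-2}$. For these marks and arrows, the density of $\p$ with respect to $\p'$ has second moment $e^{\mu\eta^2}\le C$ under $\p'$. The Cauchy--Schwarz inequality gives $\p'(H)\geq\p(H)^2/C\geq c$.

Dividing all times by $1+\eta$ transforms $\p'$ into $\p$. It transforms a path $\gamma$ that realizes $H$ into the path $s\mapsto\gamma((1+\eta)s)$ on $[0,L/(1+\eta)]$. Since $\eta L=w^{3/2}$, the new path lies in $\mathcal T(z,W)$ with $W=Cw^{3/2}$. Its $1$-deficit is at most
\[
\frac{L}{1+\eta}-L\rho_1(v)+Cw\le-\frac{w^{3/2}}{2}+1+Cw<-W^{1-\beta}.
\]
Under $\p$, such a path thus exists with probability at least $c$. By Lemma \ref{nogain} this probability is at most $W^{-\beta}$, which is a contradiction for large $n$. \qed

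\section{The genealogy of the front and coexistence}\label{sec_gen}

In this section $\xi=\xi^A$ for a finite non-empty set $A$. Let $I_s$ be the number of individuals alive at time $s$ that have descendants at all later times. We can now state our main result.

\begin{theorem}\label{main}
Let $d=2$ and $\lambda>\lambda_c$.
\begin{itemize}
\item[(i)] Almost surely on the event that $\xi$ survives, $I_s\to\infty$ as $s\to\infty$.
\item[(ii)] Let $k\geq2$, and start the process \eqref{rates} from any configuration with finitely many individuals in which all the $k$ types are present. Then, with positive probability, all the $k$ types are present at all times.
\end{itemize}
\end{theorem}

\subsection{Ancestral paths of individuals at the front}
In the stationary process ancestral paths are slow. This comes from the renewal structure discovered by Neuhauser \cite{N}; see also \cite{V}. A proof of the form that we need is included in Appendix \ref{App_B}.

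\begin{lemma}\label{slow}
W.o.p.\ as $n\to\infty$, if $0\in\ox_0$, then the ancestral path of $(0,0)$ for $\ox$ stays within Euclidean distance $n^{2/3}$ of the origin during $[-n,0]$.
\end{lemma}

Almost surely on survival, the following properties hold for all sufficiently large $t$.
\begin{itemize}
\item[(P1)] $\xi_t\subset(t+3t^\alpha)\B$. Every path on $[s,t]$ with $s\geq0$ and $\gamma(s)\in\xi_s$ satisfies $\|\gamma(t)-\gamma(s)\|\le t-s+2t^\alpha$.
\item[(P2)] $\xi_t$ and $\ox_t$ agree on $(t-2t^\alpha)\B$.
\item[(P3)] If $t$ is an integer and $x\in\xi_t\cap\ox_t$, then the ancestral path of $(x,t)$ for $\ox$ stays in $x+t^\alpha\B$ during $[0,t]$.
\item[(P4)] If $t$ is an integer and $v\in\partial\B$, then there is $x\in\xi_t$ with $\|x-tv\|\le4t^\alpha$.
\end{itemize}
All four follow from the Borel--Cantelli lemma. For (P1) we use Proposition \ref{shape}(a) with $n=\lceil t\rceil$ and $r=\sqrt n$. Part (b), applied to a site $x\in A$ with $(x,0)\to\infty$, shows that $\ox_t\cap(t-2t^\alpha)\B\subset\xi_t$. Conversely, (K1), duality and (P1) show that $\xi_t\subset\ox_t$ at some integer time, and hence at all later times. This gives (P2). Property (P3) follows from Lemma \ref{slow}. Finally, by (K1) and duality, w.o.p.\ $\ox_t$ meets every disc of radius $\sqrt t$ centred in $t\B$. Taking the centre $(t-3t^\alpha)v$ and using (P2), we obtain (P4).

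We fix a realization with these properties. A \emph{front line} is an ancestral path $\gamma$ for $\xi$ on an interval $[0,T]$, where $T$ is an integer and $\|\gamma(T)\|\geq T-6T^\alpha$. Below, $s_0$ is a large number that depends on the realization, but not on $T$ or $\gamma$.

\begin{lemma}\label{depth}
Every front line satisfies $\|\gamma(s)\|\geq s-10s^\alpha$ for all $s\in[s_0,T]$.
\end{lemma}

\begin{proof}
Let $h(s)=s-\|\gamma(s)\|$. By (P1),
\begin{equation}\label{hmono}
h(u')\geq h(u)-2(u')^\alpha,\qquad s_0\le u\le u'\le T.
\end{equation}
It is therefore enough to show that $h(s)\le7s^\alpha$ when $s$ is an integer. Suppose that $h(s)>6s^\alpha$, and let $t\le T$ be the first integer after $s$ with $h(t)\le6t^\alpha$. Applying \eqref{hmono} from the integers in $[s,t-1]$, we get $h(u)\geq3u^\alpha$ for all real $u\in[s,t]$. By (P2), the restriction of $\gamma$ to $[s,t]$ is then ancestral for $\ox$ as well. Now (P3) gives $\|\gamma(t)-\gamma(s)\|\le t^\alpha$, and so
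\[
h(s)\le h(t)-(t-s)+t^\alpha\le7t^\alpha-(t-s)\le7s^\alpha.
\]
The last inequality holds because $u\mapsto7u^\alpha-u$ is decreasing on $[s_0,\infty)$.
\end{proof}

For a front line we write $v_s=\gamma(s)/\|\gamma(s)\|$. The point of the next estimate is that it is uniform in $T$.

\begin{proposition}\label{direction}
There is a constant $\delta>0$ such that every front line satisfies $g(v_s,v_T)\le s^{-\delta}$ for all $s\in[s_0,T]$.
\end{proposition}

\begin{proof}
(i) Let $s_0\le s\le t\le T$ and choose $\rho\in\mathcal R$ with $\rho(v_t)=1$. By Lemma \ref{depth} and (P1),
\[
\rho(\gamma(s))\geq\|\gamma(t)\|-\|\gamma(t)-\gamma(s)\|\geq s-12t^\alpha,\qquad s/2\le\|\gamma(s)\|\le s+3t^\alpha.
\]
Hence $g(v_s,v_t)\le1-\rho(v_s)\le30t^\alpha/s$. This is at most $s^{-1/50}$ when $t\le s^{8/7}$.

(ii) Fix an integer $m$ such that $b:=(8/7)^m\geq1/\kappa$, and put $\sigma=\kappa^m/50$. We enlarge $s_0$ so that $s_0^{-\sigma}\le\varepsilon_0$. Apply (i) between consecutive times of the form $t\wedge s^{(8/7)^j}$, $0\le j\le m$, and then apply Theorem \ref{three} at most $m$ times. We obtain
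\begin{equation}\label{epoch}
g(v_s,v_t)\le s^{-\sigma},\qquad s_0\le s\le t\le T\wedge s^b.
\end{equation}

(iii) We prove the proposition with $\delta=\kappa\sigma$, by induction on the least $j\geq1$ such that $s^{b^j}\geq T$. For $j=1$ it follows from \eqref{epoch}. For $j>1$ take $t=s^b$. The induction hypothesis gives $g(v_t,v_T)\le s^{-b\kappa\sigma}\le s^{-\sigma}$. Together with \eqref{epoch} and Theorem \ref{three}, this yields $g(v_s,v_T)\le s^{-\kappa\sigma}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
(i) By Theorem \ref{three}, the condition $g(x,y)=0$ defines an equivalence relation on $\partial\B$. Its classes are closed, and there are at least two of them because $g(x,-x)=2$. Since $\partial\B$ is connected, there are infinitely many classes. Given $k$, we can thus find $u_1,\dots,u_k\in\partial\B$ and $g_0>0$ such that $g(u_i,u_j)>g_0$ for $i\ne j$.

For a large integer $T$, use (P4) to choose $x_i\in\xi_T$ with $\|x_i-Tu_i\|\le4T^\alpha$. The ancestral paths $\gamma_1,\dots,\gamma_k$ of these individuals are front lines. By continuity of $g$, their final directions satisfy $g(v^i_T,v^j_T)>g_0$ for $i\neq j$ and all large $T$.

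Take $s\geq s_0$ so large that $s^{-\delta}\le\varepsilon_0$ and $s^{-\kappa\delta}\le g_0$. If $\gamma_i(s)=\gamma_j(s)$, then Proposition \ref{direction} and Theorem \ref{three} give $g(v^i_T,v^j_T)\le g_0$, and so $i=j$. Consequently, for all large $T$, at least $k$ of the individuals alive at time $s$ have descendants at time $T$. The set of such individuals is finite and decreases with $T$. Hence $I_s\geq k$ for all large $s$.

(ii) By (i) and the Markov property at a suitable integer time, there are a finite set $A'$ and distinct sites $x_1,\dots,x_k\in A'$ with the following property: with positive probability, each $(x_i,0)$ has descendants at all times in $\xi^{A'}$. By (M), the same is true in $\xi^{\{x_1,\dots,x_k\}}$. Therefore \eqref{coex} holds for the configuration $\zeta$ that has one individual of type $i$ at $x_i$ for each $i$, and no other individual.

It remains to see that $\zeta$ is reached with positive probability from any finite configuration containing all the types. First let all individuals die except one of each type. An individual can then be moved to a vacant neighbouring site by a birth followed by the death of the parent. Such moves connect any two placements of $k$ labelled individuals in $\Z^2$. Indeed, the moves are reversible, the individuals can be spread far apart one at a time starting with a rightmost one, and individuals that are far apart do not obstruct each other. Every finite sequence of allowed transitions has positive probability, and the Markov property completes the proof. \qed

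\section{Biological remarks and higher dimensions}\label{sec_rem}

\begin{enumerate}
\item Local and global diversity: By Neuhauser's clustering theorem, two neutral types do not share a bounded region of the plane in equilibrium. Theorem \ref{main} shows that they can nevertheless both persist in a colony with finitely many founders. This is in line with the neutral sectors observed in expanding microbial colonies \cite{HHRN}.
\item The role of the front: The front of the colony is a curve, and ancestral lines on it would be expected to merge if they could travel around it. Proposition \ref{direction} rules out such motion. Up to a small error, the direction of an ancestral line can only move within one flat piece of the limit shape.
\item Higher dimensions: We have not proved \eqref{coex} for $d\geq3$. The dimension is used in an essential way only in Section \ref{sec_flat}, where two deficits determine the position of a path through \eqref{coord}. What is missing for $d\geq3$ is therefore the analogue of Theorem \ref{three}, which would follow, for example, from uniform curvature of the limit shape.
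\end{enumerate}

\begin{appendix}
\section{Proof of Proposition \ref{shape}}\label{App_A}

We first prove a martingale concentration bound and then deduce a rate of convergence. This scheme goes back to the work of Kesten \cite{Ke} and Alexander \cite{A} on first-passage percolation. In this appendix $\xi=\xi^{\{0\}}$, and $\mathcal F_s$ is generated by the marks and arrows up to time $s$. By (K4), every union bound below involves only polynomially many sites.

\textit{Step 1.} We show that there are numbers $m_t(\rho)$, with $m_t(\rho)/t\to1$ uniformly in $\rho\in\mathcal R$, such that for each $\rho$, w.o.p.\ as $t\to\infty$,
\begin{equation}\label{conc}
\xi_t=\emptyset\qquad\text{or}\qquad\Big|\max_{x\in\xi_t}\rho(x)-m_t(\rho)\Big|\le t^{3/5}.
\end{equation}
In this step $r=t/\lfloor t^{9/10}\rfloor$, and $s\geq r$ and $u\geq0$ denote multiples of $r$ not exceeding $t$. For a finite set $A$, let $A^+$ be the set of sites within distance $3C_1r$ of $A$, and put
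\[
\Phi(A)=t^2\wedge\max\big(\{0\}\cup\rho(A)\big),\qquad f_u(A)=\E[\Phi(\xi^A_u)].
\]
Both functions are increasing in $A$. Since $0\le\Phi\le t^2$, an inequality between values of $\Phi$ that holds w.o.p.\ also holds w.o.p.\ for their conditional expectations, up to an additive error $1$. This follows from Markov's inequality applied to the conditional probability of the exceptional event.

First, w.o.p.,
\begin{equation}\label{haus}
\xi_{s+r}\subset\xi_s^+\qquad\text{and}\qquad\xi_s\subset\xi_{s+r}^+.
\end{equation}
The first inclusion follows from (K4). For the second, each site of $\xi_s$ is reached from some $r$-source $(x,s-r)$ with $x\in\xi_{s-r}$. By (K1) this source is also connected to time $s+r$, and (K4) bounds the distances.

Second, w.o.p.,
\begin{equation}\label{fat}
f_u(\xi_s^+)\le f_u(\xi_s)+Cr.
\end{equation}
This is clear for $u=0$, so let $u\geq r$. Put $h=5C_1r/c_0$, and let $\zeta$ be the contact process started at time $s+h$ from the set $\xi_s^+$, on the same graphical construction. If $y\in\zeta_{s+h+r}$, then $(y,s+h+r)$ is an $r$-sink. By (K4), $y$ lies within distance $5C_1r$ of some $x\in\xi_{s-r}$ such that $(x,s-r)$ is an $r$-source. By (K1), duality and (K2), w.o.p.\ all such pairs are joined by paths. Hence $\zeta_{s+h+u}\subset\xi_{s+h+u}$, and (K4) gives $\Phi(\zeta_{s+h+u})\le\Phi(\xi_{s+u})+Cr$. Conditioning on $\mathcal F_s$ yields \eqref{fat}.

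Consider the martingale $M_s=\E[\Phi(\xi_t)\mid\mathcal F_s]=f_{t-s}(\xi_s)$ at the times $r,2r,\dots,t$. With $u=t-s-r$,
\[
M_{s+r}-M_s=\big(f_u(\xi_{s+r})-f_u(\xi_s)\big)+\E\big[\Phi(\xi_{t-r})-\Phi(\xi_t)\mid\mathcal F_s\big].
\]
W.o.p.\ the first term is $O(r)$ by \eqref{haus} and \eqref{fat}, and the second is $O(r)$ by \eqref{haus}. The increments are always bounded by $t^2$, so their $L^p$ norms are $O(r)$ for each $p\geq2$. By Burkholder's inequality, the $L^p$ norm of $M_t-M_r$ is $O(\sqrt{tr})=O(t^{11/20})$.

Let $Q=\{x\in\Z^2:|x|\le C_1r\}$ and $m_t(\rho)=f_{t-r}(Q)$. W.o.p., either $\xi_r$ is empty or $\xi_r\subset Q\subset\xi_r^+$. In the latter case $|M_r-m_t(\rho)|\le Cr$ by \eqref{fat}. This proves \eqref{conc} with $\Phi(\xi_t)$ in place of the maximum. By (K3), (K1) and duality, $\xi_t/t\to\B$ in the Hausdorff distance almost surely on survival. It follows that $m_t(\rho)/t\to1$ uniformly in $\rho$. The truncations in $\Phi$ are then immaterial, and \eqref{conc} is proved.

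\textit{Step 2.} We show that, w.o.p.\ as the integer $\ell$ tends to infinity,
\begin{gather}
\xi_\ell\subset(\ell+\ell^{2/3})\B,\label{outer}\\
\text{if }(0,0)\to\infty,\text{ then }\max\{\rho(y):(0,0)\to(y,\ell)\to\infty\}\geq\ell-\ell^{2/3}\text{ for all }\rho\in\mathcal R.\label{inner}
\end{gather}
Fix $\rho$ and write $m_\ell=m_\ell(\rho)$. Take a path from $(0,0)$ to a site that maximizes $\rho$ on $\xi_\ell$. By (K1), w.o.p.\ an infinite path branches off it at time $\ell-\sqrt\ell$. By (K4) and \eqref{conc}, w.o.p.\ on survival the maximum in \eqref{inner} is therefore at least $m_\ell-2\ell^{3/5}$.

W.o.p., this lower bound and the upper bound in \eqref{conc} hold for all translates of the origin by points of $\Z^2\times\Z$ within distance $\ell^3$. Concatenating $\ell$ blocks of duration $\ell$, we see that on survival $\max\rho(\xi_{\ell^2})$ is within $2\ell^{8/5}$ of $\ell m_\ell$. Survival has positive probability, so comparison with \eqref{conc} at time $\ell^2$ gives the deterministic bound
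\[
\big|m_{\ell^2}/\ell^2-m_\ell/\ell\big|\le3\ell^{-2/5}
\]
for large $\ell$. Summing along $\ell,\ell^2,\ell^4,\dots$ we obtain $|m_\ell-\ell|\le4\ell^{3/5}$. Now \eqref{outer} and \eqref{inner} follow by using a $1/\ell$-net of $\mathcal R$ together with (K4).

\textit{Step 3.} Let $y\in\Z^2$ satisfy $\|y\|\le t-t^\alpha$. We show that, w.o.p.\ as $t\to\infty$,
\begin{equation}\label{target}
(0,0)\to\infty\ \text{ and }\ y\in\ox_t\quad\Longrightarrow\quad(0,0)\to(y,t).
\end{equation}
We steer the path as in Blackwell's approachability theorem \cite{B}. Let $\ell=\lfloor\sqrt t\rfloor$, choose an integer $N$ with $t-t^\alpha\le N\ell\le t-t^\alpha/2$, and put $v=y/(N\ell)\in\B$. We may assume that all translates of \eqref{outer} and \eqref{inner} within distance $\ell^3$ hold.

Start from $x_0=0$. Given $x_j$ with $(x_j,j\ell)\to\infty$, let $e_j=j\ell v-x_j$. Apply \eqref{inner} at $(x_j,j\ell)$ to a form $\rho\in\mathcal R$ of which $\langle e_j,\cdot\rangle$ is a non-negative multiple. This gives $x_{j+1}$ such that $(x_j,j\ell)\to(x_{j+1},(j+1)\ell)\to\infty$ and $\langle e_j,e_{j+1}-e_j\rangle\le C|e_j|\ell^{2/3}$. By \eqref{outer} we also have $|e_{j+1}-e_j|\le C\ell$. Thus $E=\max_{j\le N}|e_j|$ satisfies
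\[
E^2\le CN\big(E\ell^{2/3}+\ell^2\big),
\]
and so $|y-x_N|\le E\le Ct^{5/6}$. The remaining time $t-N\ell$ is at least $t^\alpha/2$, and $\alpha>5/6$. Hence (K2) shows that w.o.p.\ $(x_N,N\ell)\to(y,t)$.

\textit{Step 4.} Let $n$ and $r$ be as in the proposition. By (K4), (K1), duality and a union bound, the following statements hold w.o.p.\ in the space-time box of radius $n^{17}$.
\begin{itemize}
\item Paths of duration at most $\sqrt r$ move by at most $r/2$ in the norm $\|\cdot\|$.
\item At integer times, every $(r-1)$-source starts an infinite path and every $(r-1)$-sink belongs to $\ox$.
\item All integer translates of \eqref{outer} and \eqref{target} hold for integer durations between $\sqrt r-2$ and $n^{16}$.
\end{itemize}
For $u\le\sqrt r$, (a) is the first statement. For larger $u$, cut the path at times $\lceil s\rceil$ and $\lfloor t\rfloor$ and apply \eqref{outer} to the middle part.

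For (b), follow the path of duration $r$ from the source up to time $\lceil s\rceil$, and follow the path into the sink back to time $\lfloor t\rfloor$. We reach an $(r-1)$-source $(x',\lceil s\rceil)$ and an $(r-1)$-sink $(y',\lfloor t\rfloor)$. With $u'=\lfloor t\rfloor-\lceil s\rceil\geq2r-2$ we have $\|y'-x'\|\le u-u^\alpha-r\le u'-(u')^\alpha$, and \eqref{target} joins these two points. \qed

\section{Proof of Lemma \ref{slow}}\label{App_B}

Let $S=\{0\in\ox_0\}$, and let $\mathcal G_k$ be generated by the marks and arrows in $(-k,0]$. For an integer $k\geq1$, let $\xi^{(k)}$ be the process started from $\Z^2$ at time $-k$. If $0\in\xi^{(k)}_0$, as is the case on $S$, let $\gamma_k$ be the ancestral path of $(0,0)$ for $\xi^{(k)}$ on $[-k,0]$, and put $y_k=\gamma_k(-k)$. The path $\gamma_k$ is $\mathcal G_k$-measurable. Define
\[
\tau=\min\{k\geq1:y_k\in\ox_{-k}\}.
\]
By (M), $\gamma_\tau$ is the ancestral path of $(0,0)$ for $\ox$ on $[-\tau,0]$.

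\textit{Step 1.} The time $\tau$ has an exponential moment on $S$. Let $k_1=1$. If $k_i$ is finite and $y_{k_i}$ exists, let $k_{i+1}$ be the first integer $k>k_i$ such that $y_{k_i}\notin\xi^{(k)}_{-k_i}$. In all other cases, or if there is no such integer, put $k_{i+1}=\infty$. These are stopping times for $(\mathcal G_k)$. Given $\mathcal G_{k_i}$, the increment $k_{i+1}-k_i$ is infinite with probability at least $\p(S)>0$. By (K1) and duality, it has an exponential tail on the event that it is finite. So there are $\eta>0$ and $p<1$ such that
\[
\E\big[e^{\eta k_{i+1}};k_{i+1}<\infty\big]\le p\,\E\big[e^{\eta k_i};k_i<\infty\big].
\]
On $S$, the time $\tau$ is at most the last finite $k_i$. Summing over $i$ gives $\E[e^{\eta\tau};S]<\infty$.

\textit{Step 2.} The time $\tau$ is a renewal time. Suppose that $y_k\in\ox_{-k}$ and $j<k$. If $y_j\in\xi^{(k)}_{-j}$, then by (M) the path $\gamma_k$ passes through $(y_j,-j)$, and so $y_j\in\ox_{-j}$. The converse holds because $\ox\subset\xi^{(k)}$. Therefore
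\[
\{\tau=k,\ y_k=y\}=\big\{y_k=y,\ y_j\notin\xi^{(k)}_{-j}\text{ for }1\le j<k\big\}\cap\{y\in\ox_{-k}\}.
\]
The first event on the right belongs to $\mathcal G_k$. The second is a translate of $S$ that depends only on the construction before time $-k$. It follows that, under $\p(\,\cdot\mid S)$, the ancestral path of $(0,0)$ for $\ox$ is a concatenation of independent copies of $\gamma_\tau$.

\textit{Step 3.} By Step 1 and (K4), $\sup|\gamma_\tau|$ has moments of all orders. By the symmetry $x\mapsto-x$, the displacement $y_\tau$ has mean zero. At most $\lceil n\rceil$ pieces are needed to cover $[-n,0]$. The inequalities of Doob and Burkholder then show that, for every $p\geq2$, the largest displacement during $[-n,0]$ has $L^p$ norm $O(\sqrt n)$ under $\p(\,\cdot\mid S)$. The lemma follows from Markov's inequality. \qed
\end{appendix}

\end{document}
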